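\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}
\title{Convergent normal forms at CR singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
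\maketitle

\begin{abstract}
Moser and Webster found that normalizing transformations can diverge at a complex tangent of a real surface in $\C^2$. We show that such divergence is exceptional for submanifolds of $\C^N$ of real dimension $m>N$. Unless it solves an algebraic differential equation depending only on $m$ and $N$, a connected real-analytic submanifold has a complete convergent normal form at each of its points, however degenerate. We also prove that a formal equivalence can diverge only in the presence of infinitesimal automorphisms, and we extend the convergence theorem of Baouendi, Mir and Rothschild to CR singular points. For generic CR singularities of codimension two in $\C^N$, $N\ge3$, and for a class of singularities of higher codimension, we obtain a convergent normal form defined, like that of Chern and Moser, by linear conditions.
\end{abstract}

\section{Introduction}

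We are concerned with normal forms of a real-analytic submanifold $M\subset\C^N$ at points where $M$ need not be a CR manifold. Let $m$ be its real dimension and $d=2N-m$ its codimension. The complex tangent space $T^c_pM$ has complex dimension $n\ge m-N$. One calls $M$ \emph{generic} at $p$ if equality holds, and $p$ a \emph{CR singularity} if $n$ is not locally constant. For $2\le d\le N$, singularities appear in real codimension $2(m-N+1)$ on $M$ and survive small perturbations.

Take coordinates $Z=(z,w)\in\C^n\times\C^{N-n}$ centered at $p$ with $T_p^cM=\{w=0\}$, and give $z$ weight $1$ and $w$ weight $2$. Then $M=\{\rho+\tilde\Phi=0\}$, where $\tilde\Phi$ consists of terms of weight at least $3$ and
\begin{equation}\label{e:quadric}
\rho_j=\bar z^tJ_jz+\real\big(B_j(z)+\lambda_j(w)\big),\qquad j=1,\dots,d.
\end{equation}
Here the $J_j$ are Hermitian, the $B_j$ are quadratic forms, and the $\lambda_j$ are complex linear forms, independent over $\R$. The model of $M$ is the \emph{quadric} $\cQ=\{\rho=0\}$. At a generic point the $\lambda_j$ are independent over $\C$, and $\cQ$ is the usual quadric of the Levi form. At a CR singularity of codimension two it can be written
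\begin{equation}\label{e:codim2}
w=\bar z^tAz+2\real B(z),\qquad (z,w)\in\C^n\times\C,
\end{equation}
with an arbitrary matrix $A$ and a quadratic form $B$.

Chern and Moser \cite{CM} constructed a normal form for Levi-nondegenerate hypersurfaces and proved that it is \emph{convergent}: the formal normalizing maps of an analytic germ are holomorphic. Beloshapka \cite{Be} extended the formal theory to higher codimension. Lamel and Stolovitch \cite{LS}, whose paper is our starting point, made the normal form explicit and proved convergence under an additional condition on it. Convergent normal forms are known for some Levi-degenerate hypersurfaces \cite{KZ,KK}, and a convergence criterion for normal forms obtained from moving frames is given in \cite{OSV}. A natural formal normal form may well diverge \cite{Ko}; see the survey \cite{KKZ}.

The study of CR singularities began with Bishop \cite{Bi}. For $m=N$, Moser and Webster \cite{MW} obtained a convergent normal form at elliptic points with nonzero Bishop invariant. At hyperbolic points they met small divisors, and germs that are formally but not holomorphically equivalent. Later work in this dimension includes \cite{HY1,GS}, and Coffman \cite{Co1} proved convergence for the nondegenerate singularity with $m<N$. For $m>N$ the literature concentrates on codimension two. Coffman \cite{Co2} classified the quadrics \eqref{e:codim2} for $n=2$. Huang and Yin \cite{HY2} proved that a germ formally equivalent to $w=|z|^2$ is holomorphically equivalent to it, and Burcea \cite{Bu} gave a formal normal form for perturbations of that quadric. Levi-flat and nowhere minimal singularities are treated in \cite{GL,FH}. A recent survey is \cite{GS2}. To our knowledge, neither a convergent normal form nor the convergence of formal equivalences was known for an open set of CR singular germs with $m>N$.

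We begin with formal equivalences. An \emph{infinitesimal automorphism} of $M$ at a point is a germ of holomorphic vector field whose real part is tangent to $M$. We call $M$ \emph{holomorphically nondegenerate} if no nonzero germ, at any point, has both its real and imaginary parts tangent to $M$. The finite type condition extends to CR singular points by means of Segre chains (Definition \ref{d:ft}).

\begin{theorem}\label{t:1}
Let $M\subset\C^N$ be a connected real-analytic submanifold and let $p\in M$ be any point. Assume one of the following:
\begin{itemize}
\item[(a)] $M$ has no nonzero infinitesimal automorphism at any of its points;
\item[(b)] $M$ is holomorphically nondegenerate and of finite type at $p$.
\end{itemize}
Then every formal equivalence from $(M,p)$ to a germ of real-analytic submanifold converges.
\end{theorem}

When $M$ is generic at $p$, case (b) is due to Baouendi, Mir and Rothschild \cite{BMR}, following \cite{BER2,Mi}; our proof adapts the method of Mir \cite{Mi}. Case (a) assumes nothing about the point $p$. It says that divergence requires symmetry. Accordingly, the surfaces of \cite{MW} are totally real away from the singularity, and the hypersurfaces with divergent equivalences of Kossovskiy and Shafikov \cite{KS} are spherical at most points.

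Our main result is that for $m>N$ almost every submanifold has a convergent normal form at every one of its points.

\begin{theorem}\label{t:2}
Let $N<m<2N$. There is a proper real algebraic subset $\cE$ of a space of jets of $m$-dimensional real submanifolds of $\C^N$ with the following property. Let $M_0$ be a connected real-analytic submanifold whose jet at some point lies outside $\cE$. Then $M_0$ satisfies condition (a) of Theorem \ref{t:1}. For every $p\in M_0$, the group $\Gamma=\operatorname{Aut}(M_0,p)$ is finite, and there are integers $\ell\le K$ and a set $\cN$ of formal submanifolds, given by the polynomial conditions \eqref{e:NF} on Taylor coefficients, such that:
\begin{enumerate}
\item For every formal submanifold $M$ with the same $K$-jet at $p$ as $M_0$, there is a unique formal map $H$ with the $\ell$-jet of the identity such that $H^{-1}(M)\in\cN$. Its coefficients are polynomials in those of $M$.
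\item If $M$ is real-analytic, then $H$ and the normal form $H^{-1}(M)$ converge.
\item Two such real-analytic germs $M,M'$ are biholomorphically equivalent if and only if $\gamma(M)$ and $M'$ have the same normal form for some $\gamma\in\Gamma$.
\end{enumerate}
\end{theorem}

By polynomial interpolation at two points, every finite jet at $p$ is the jet of some $M_0$ as in the theorem. Moreover, if a germ does not solve the equation $\cE$, this is visible on one of its finite jets. In this sense the exceptional germs have infinite codimension: no degeneracy of the complex tangent or of the quadric is excluded. Nothing of the kind holds for $m\le N$.

The conditions defining $\cN$ are nonlinear, and we do not compute $\cE$. The Chern--Moser normal form does more: it applies to all perturbations of a quadric, and it parametrizes them by a linear space. Our third result achieves this for a large class of quadrics. We write $\fg_+$ for the span of the quasihomogeneous infinitesimal automorphisms of $\cQ$ of positive weight.

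\begin{theorem}\label{t:3}
Let $\cQ$ be a holomorphically nondegenerate quadric. Assume one of the following:
\begin{itemize}
\item[(i)] $\cQ$ is given by \eqref{e:codim2}, and there is $e\in\C^n$ such that $B(e)=0$, $\bar e^tAe\ne0$, and $Ae$, $A^*e$ are linearly independent;
\item[(ii)] $d$ is arbitrary, and $\sum c_jJ_j$ has rank at least $4d^2$ for every $c\in\R^d\setminus\{0\}$.
\end{itemize}
Then $\fg_+$ is finite dimensional, and after a quasihomogeneous change of coordinates and a linear change of $\rho$, the linear space $\cN_\rho$ defined in \eqref{e:Nrho} has the following property. For every formal $M=\{\rho+\tilde\Phi=0\}$ and every $Y\in\fg_+$, there are a unique $\Phi\in\cN_\rho$ and a unique formal map $H=\id+X$, with $X$ of positive weight and with orthogonal projection $Y$ on $\fg_+$, such that
\[
H^{-1}(M)=\{\rho+\Phi=0\}.
\]
If $M$ is real-analytic, then $H$ and $\Phi$ converge.
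\end{theorem}

The weight zero part of an equivalence between two perturbations of $\cQ$ is an automorphism of $\cQ$. The analytic germs with quadric $\cQ$ are therefore classified by the convergent elements of $\cN_\rho$, up to the finitely many parameters in the isotropy of $\cQ$. Case (ii) allows CR singular as well as Levi-nondegenerate quadrics; for the latter, no condition on the normal form as in \cite{LS} is needed. In codimension two we obtain:

\begin{corollary}\label{c:4}
For every $n\ge2$, Theorem \ref{t:3} applies to a dense open set of quadrics \eqref{e:codim2}. If $A$ is invertible and either $B=0$ or $\operatorname{rank}B\ge3$, its conclusion holds if and only if $A$ is not a complex multiple of a Hermitian matrix.
\end{corollary}

The convergence proofs of \cite{CM,LS} solve differential equations along a submanifold of $M$ transverse to $T^c_pM$. At a singularity \eqref{e:codim2} there is no such submanifold, and we proceed differently. For Theorem \ref{t:2} we use differential invariants, as in Cartan's method, to produce canonical coordinates on a horn with vertex $p$, and we normalize the regular part of their Laurent expansion. For Theorem \ref{t:3} we take, as in \cite{LS}, the orthogonal complement of the image of the linearized operator. We do not, however, write $M$ as a graph, and we replace the Fischer product by the $L^2$ product of the torus of a thin polydisc. The Segre varieties of the points of this torus pass deep inside the polydisc, and this gives an estimate uniform in the weight.

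\section{Framework}

The base point is always the origin. A bar over a power series conjugates its coefficients. The general results that we use are collected in the Appendix.

\subsection{Complexification}
A germ $M$ is given by a real defining function $\varrho(Z,\bar Z)$ with values in $\R^d$, or by an embedding $F\colon(\R^m,0)\to(\C^N,0)$, which extends holomorphically to a ball $U\subset\C^m$. The complexification $\cM=\{\varrho(Z,\zeta)=0\}$ is parametrized by $(F,\bar F)$. Formal submanifolds are defined in the same way. An invertible formal map $H$ fixing $0$ is a \emph{formal equivalence} from $M$ to $M'$ if
\begin{equation}\label{e:equiv}
\varrho'(H(Z),\bar H(\zeta))=C(Z,\zeta)\,\varrho(Z,\zeta)
\end{equation}
for an invertible formal matrix $C$. Equivalently, $H\circ F=F'\circ\phi$ for an invertible real formal map $\phi$.

\subsection{Nondegeneracy and finite type}
If $F$ has generic rank less than $N$, then near most points $M$ lies in a complex hypersurface, and all vector fields vanishing there are tangent to $M$. Thus $F$ has generic rank $N$ in both cases of Theorem \ref{t:1}.

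A connected generic submanifold is holomorphically nondegenerate if and only if it is finitely nondegenerate on a dense set \cite[Chapter XI]{BER}. Hence $M$ is holomorphically nondegenerate if and only if $F$ has generic rank $N$ and
\begin{equation}\label{e:nondeg}
\text{the rows of the matrices }\ \Lambda_1\cdots\Lambda_r\big(\varrho_\zeta(F,\bar F)\big),\ r\ge0,\ \text{ have generic rank }N,
\end{equation}
where the $\Lambda_i$ run over the holomorphic vector fields on $U$ with $\Lambda_i\bar F=0$. It is enough to use the fields obtained from the minors of $D\bar F$ by Cramer's rule. By conjugation, one may exchange the roles of $(Z,F)$ and $(\zeta,\bar F)$.

\begin{definition}\label{d:ft}
The germ $M$ is of \emph{finite type} if there are holomorphic germs $x_0,\dots,x_k\colon(\C^s,0)\to(\C^m,0)$, with $x_0=0$, such that $F\circ x_k$ has generic rank $N$ and, for each $j$, either $F\circ x_j=F\circ x_{j-1}$ or $\bar F\circ x_j=\bar F\circ x_{j-1}$.
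\end{definition}

If $M$ is generic at $0$, this is the characterization of finite type by Segre sets \cite[Chapter X]{BER}.

\subsection{Jets}
Let $J^k$ be the variety of $k$-jets at $0$ of $m$-dimensional complex submanifolds of $\C^N\times\C^N$ through $0$. It is smooth and irreducible. Each linear splitting $\C^m\oplus\C^d$ gives an affine chart, consisting of graphs of maps $h$, with coordinates $\partial^\alpha h(0)$, $1\le|\alpha|\le k$. The jets of complexifications are Zariski dense. The connected algebraic group $G^k$ of $k$-jets of biholomorphisms $(H_1(Z),H_2(\zeta))$ fixing $0$ acts on $J^k$.

We denote by $j^k_M(x)\in J^k$ the jet of the translate $\cM-(F(x),\bar F(x))$. If $H\circ F=F'\circ\phi$ is a formal equivalence, the chain rule gives
\begin{equation}\label{e:jets}
j^k_{M'}(\phi(x))=g(x)\cdot j^k_M(x),\qquad g\in G^k(\C[[x]]),
\end{equation}
where $g(x)$ is formed from the derivatives of $(H,\bar H)$ at $(F(x),\bar F(x))$.

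\subsection{Inner product and normalization conditions for quadrics}\label{ss:inner}
We declare the monomials $Z^\alpha\zeta^\beta$, where $\zeta=\bar Z$, to be orthonormal, and the components of vectors and matrices to be orthogonal. The norm $\|\cdot\|$ is that of $L^2(\T\times\T)$, where $\T=\{|Z_1|=\dots=|Z_N|=1\}$. On real subspaces we use the real part of the product. If $|P|_1$ is the sum of the moduli of the coefficients of $P$, then $\|PQ\|\le|P|_1\|Q\|$.

A vector field $X=(f,g)$ has weight $\nu$ if $f$ and $g$ have weights $\nu+1$ and $\nu+2$. For such an $X$ and a real $d\times d$ matrix $V(Z,\bar Z)$ of weight $\nu$, put
\[
\cL(X,V)=\rho_ZX+\rho_{\bar Z}\bar X+V\rho .
\]
This is an $\R^d$-valued polynomial of weight $\nu+2$. The space $\fg_\nu$ of infinitesimal automorphisms of $\cQ$ of weight $\nu$ consists of those $X$ with $\cL(X,V)=0$ for some $V$.

Let $\cN_\rho$ be the space of $\R^d$-valued series $\Phi$ of weight at least $3$ that are orthogonal to the image of $\cL$. Write $P^*$ for the adjoint of multiplication by $P$; for a monomial $P$, it divides by $P$ the monomials that are divisible by $P$ and deletes the others. Then $\cN_\rho$ is given by
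\begin{equation}\label{e:Nrho}
\rho_j^*\Phi_i=0\quad(1\le i,j\le d),\qquad
\sum_{j=1}^d\Big(\frac{\partial\rho_j}{\partial Z_l}\Big)^{\!*}\Phi_j\Big|_{\bar Z=0}=0\quad(1\le l\le N).
\end{equation}

\section{Convergence of formal equivalences: Proof of Theorem \ref{t:1}}

Let $H\circ F=F'\circ\phi$ be a formal equivalence from $M$ to a real-analytic germ $M'$.

\subsection{Manifolds without infinitesimal automorphisms}
Assume (a). We first show that at most points there is no formal symmetry either. Consider the linear system
\begin{equation}\label{e:linsys}
d(\xi F_i)\wedge dF_1\wedge\dots\wedge dF_N=0,\qquad d(\xi\bar F_i)\wedge d\bar F_1\wedge\dots\wedge d\bar F_N=0\qquad(1\le i\le N)
\end{equation}
for a vector field $\xi$ on $U$. Where $F$ and $\bar F$ are submersions, its holomorphic (formal) solutions are the restrictions of the holomorphic (formal) fields $(X(Z),X'(\zeta))$ tangent to $\cM$. At a real point, such a pair gives the infinitesimal automorphisms $X+\bar X'$ and $i(X-\bar X')$, so every holomorphic solution vanishes. By (A4), the system has no nonzero formal solution at the real points outside a proper analytic subset $U_0$ of $U$.

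For $k\ge1$ let $\Sigma_k\subset J^k$ be the Zariski closure of $G^k\cdot j^k_M(U)$. It is invariant, and it is irreducible because $G^k\times U$ is connected. Let $\Sigma_k^0\subset\Sigma_k$ and the tuple of invariants $I^k$ be given by (A3). The set $U_k$ of points $x$ with $j_M^k(x)\notin\Sigma_k^0$ is a proper analytic subset of $U$. Choose a real point $x\in U$ outside all the $U_k$, $k\ge0$, and let $T_k$ be the kernel of $d(I^k\circ j^k_M)$ at $x$. It consists of the vectors that $dj^k_M$ maps to vectors tangent to the orbit.

An ambient vector field $\Xi$ moves the $k$-jet of $\cM$ at $x$ by the class of $(\Xi\varrho)|_{\cM}$ modulo terms of order $k+1$. Hence a tangent vector $v$ of $\cM$ lies in $T_k$ if and only if there is a field $\Xi=(X(Z),X'(\zeta))$ with value $v$ at $x$ such that $(\Xi\varrho)|_{\cM}$ vanishes there to order $k+1$. In particular the $T_k$ decrease. If $v$ lies in all of them, the $k$-jets of these fields form an inverse system of nonempty finite dimensional affine spaces. Its limit is nonempty and gives a formal solution of \eqref{e:linsys}, so $v=0$. Thus $T_k=0$ for some $k$. We can therefore select components $I_1,\dots,I_m$ of $I^k$ such that the meromorphic functions $I_j\circ j^k_M$ have a Jacobian determinant that is not identically zero.

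We return to the origin. The series $j_M^k$ is a point of $\Sigma_k^0$ with values in the fraction field of $\C[[x]]$. By \eqref{e:jets} so is $j^k_{M'}\circ\phi$, and $I_j$ has the same value at both. Near each of these two points, write $I_j$ as a quotient of polynomials in a chart, with denominator not vanishing at the point. We obtain convergent series $P_j,Q_j,P_j',Q_j'$, with $Q_j,Q'_j\ne0$, such that $I_j\circ j_M^k=P_j/Q_j$ and
\[
Q_j(x)P'_j(\phi(x))-P_j(x)Q_j'(\phi(x))=0,\qquad j=1,\dots,m.
\]
The gradient of the $j$-th equation with respect to $\phi$ is $Q_j\cdot(Q_j'\circ\phi)\,d(P_j/Q_j)\,(D\phi)^{-1}$, so the Jacobian determinant is nonzero. By Lemma \ref{l:artin}, without the variables $y$, the map $\phi$ converges. Then $H\circ F$ converges, and so does $H$ by (A2).

\subsection{Manifolds of finite type}
Assume (b). Let $x(t)$ be a holomorphic germ $(\C^s,0)\to(\C^m,0)$, and let $y\in\C^m$ be a new variable. We say that $x$ is \emph{good} if $H(F(x(t)+y))\in\C\{t\}[[y]]^N$.

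\begin{lemma}\label{l:good}
The following are equivalent:
\begin{enumerate}
\item $x$ is good;
\item all the series $(\partial^\alpha H)(F(x(t)))$ converge;
\item $\bar H(\bar F(x(t)+y))\in\C\{t\}[[y]]^N$;
\item all the series $(\partial^\alpha\bar H)(\bar F(x(t)))$ converge.
\end{enumerate}
\end{lemma}

\begin{proof}
Taylor's formula shows that 2 implies 1. Conversely, suppose that $G(F(x(t)+y))$ lies in $\C\{t\}[[y]]$ for a formal series $G$, and let $\delta\not\equiv0$ be an $N\times N$ minor of $DF$. Differentiating in $y$ and using Cramer's rule, we find that $\delta(x(t)+y)\,(\partial_iG)(F(x(t)+y))$ lies in this ring. Lemma \ref{l:artin}, applied to a linear equation, removes the factor $\delta$. We get 2 by iterating and setting $y=0$. In the same way, 3 and 4 are equivalent.

By symmetry it remains to deduce 3 from 1. For fields $\Lambda_i$ as in \eqref{e:nondeg} and a parameter $u\in\C^N$, put
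\[
R(x,u)=\Lambda_1\cdots\Lambda_r\big[\varrho'(H(F(x)),u)\big].
\]
The $\Lambda_i$ annihilate $u_0=\bar H\circ\bar F$, so $R(x,u_0(x))=0$. Differentiating \eqref{e:equiv} in $\zeta$ and restricting to $\cM$ gives
\[
R_u(x,u_0(x))\,D\bar H(\bar F(x))=\Lambda_1\cdots\Lambda_r\big[(C\varrho_\zeta)(F,\bar F)\big].
\]
Over the fraction field of $\C[[x]]$, the rows on the right span the smallest space that contains the rows of $\varrho_\zeta(F,\bar F)$ and is stable under the fields $\Lambda_i$. By \eqref{e:nondeg} it has dimension $N$. So we can select $N$ scalar equations with nonzero Jacobian determinant at $u_0$. Substitute $x(t)+y$ for $x$. The determinant remains nonzero, as one sees at $t=0$. The equations now belong to $\C\{t,u\}[[y]]$, by 1 and because the $\Lambda_i$ become derivations in $y$ with convergent coefficients. Lemma \ref{l:artin} gives 3.
\end{proof}

By 2 and 4, goodness depends only on $F\circ x$, and also only on $\bar F\circ x$. In Definition \ref{d:ft} the germ $x_0=0$ is good, hence so are $x_1,\dots,x_k$. Thus $H\circ F\circ x_k$ converges, and $H$ converges by (A2). This proves Theorem \ref{t:1}.

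\section{A convergent normal form at every point: Proof of Theorem \ref{t:2}}

\subsection{Step 1: Independent invariants}
This is where we use $m>N$. Let $c_k$ be the codimension of a general orbit in $J^k$. Then
\[
c_k\ge d\Big(\binom{m+k}{m}-1\Big)-2N\Big(\binom{N+k}{N}-1\Big),
\]
which grows like $k^m$. We can thus fix $k\ge2$ with $c_k-c_{k-1}\ge m$.

Take a general jet in $J^k$, represented by the graph of a polynomial $h$, and let $O$ be the tangent space of its orbit. The kernel of the differential of $J^k\to J^{k-1}$ is the space $\mathcal H_k$ of homogeneous maps $\C^m\to\C^d$ of degree $k$. Since $O$ projects onto the tangent space of the orbit below, $O\cap\mathcal H_k$ has codimension $c_k-c_{k-1}\ge m$ in $\mathcal H_k$. For $v\neq0$ the derivative $\partial_v\colon\mathcal H_{k+1}\to\mathcal H_k$ is onto, and the directions $v$ depend on $m-1$ parameters. So there is $u\in\mathcal H_{k+1}$ with $\partial_vu\notin O$ for all $v\ne0$.

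Along the graph of $h+su$, the differential at $0$ of the $k$-jet map is $v\mapsto D_0v+s\,\partial_vu$, where $D_0$ does not depend on $s$. For large $s$ it is injective modulo $O$. By (A3), there are invariant rational functions $I_1,\dots,I_m$ on $J^k$ with independent differentials along this graph.

Consider the $(k+1)$-jets at which the $I_j$ are regular, their differentials along the submanifold are independent, and the projection to the first factor $\C^N$ is a submersion. They form a nonempty invariant Zariski open set. We let $\cE$ be its complement; it meets the real jets in a proper algebraic subset.

Let $M_0$ be as in the theorem. By analyticity, its jets lie outside $\cE$ on a dense set. The flow of an infinitesimal automorphism preserves the $I_j$, so the field vanishes on $M_0$, and it is zero since $M_0$ is generic on a dense set. Thus (a) holds.

\subsection{Step 2: Canonical coordinates on a horn}
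Let $p=0$ and let $F_0$ parametrize $M_0$. Choose $v\in U$ with $j^{k+1}_{M_0}(v)\notin\cE$, $DF_0(0)v\ne0$ and $DF_0(v)v\ne0$. Choose a linear subspace $W\ni v$ complementary to $\ker DF_0(v)$. The curve $F_0(tv)$ is smooth at $t=0$, and we change holomorphic coordinates so that it becomes $(t,0,\dots,0)$.

From now on we parametrize $M_0$, and every formal $M$ tangent to it, as a graph over $T_0M_0$, by maps $F_0$ and $F_M$. In the new parameter, the line $tv$ becomes a curve $c(t)$ and $W$ becomes a submanifold $\{\omega=0\}$, where $\omega$ has $m-N$ components. In the corresponding chart of $J^k$ write $I_j=P_j/Q_j$ in lowest terms. Put $P_j^M=P_j\circ j^k_M$ and $Q_j^M=Q_j\circ j^k_M$, with the superscript $0$ for $M_0$. Let $\Theta$ be the matrix with rows $Q_j^0\,dP_j^0-P_j^0\,dQ_j^0$. By our choices, the function
\[
\det\Theta\cdot\det D(F_0,\omega)\cdot Q_1^0\cdots Q_m^0
\]
vanishes along $c$ to a finite order $a$. We put
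\[
b=2a+2,\qquad \ell=a+b+k+1,\qquad \sigma(t,y)=(t,t^by),\qquad \cR=\C[[t,y]],
\]
where $y\in\C^{N-1}$. The image of $\sigma$ is the horn. Let $\cC_L$ be the set of formal submanifolds with the same $L$-jet as $M_0$, and $\cG$ the group of formal maps with the $\ell$-jet of the identity. It acts on $\cC_\ell$.

For $M\in\cC_\ell$, consider the following $2m$ equations for $x,x'\in\cR^m$:
\begin{equation}\label{e:system}
F_M(x)=\sigma,\qquad\omega(x')=0,\qquad P_j^M(x)Q_j^0(x')=Q_j^M(x)P_j^0(x')\quad(1\le j\le m).
\end{equation}
They ask for a point of $\cM$ above $\sigma$ with the same invariants as a point of $W$. At $x=x'=c(t)$ they hold modulo $t^b$, and their Jacobian determinant is congruent modulo $t^b$ to
\[
\det\begin{pmatrix}DF_0&0\\0&D\omega\\ \Theta&-\Theta\end{pmatrix}=\pm\det\Theta\cdot\det D(F_0,\omega).
\]
Hence the determinant divides $t^a$ in $\cR$, at $(c,c)$ and at every point congruent to it modulo $t^{a+1}$. By Lemma \ref{l:tougeron}, \eqref{e:system} has a unique solution $(x,x')\equiv(c,c)$ modulo $t^{a+1}$. We define
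\[
E_M=F_0(x')\in\cR^N.
\]
A map $H=\id+(X_1,X')\in\cG$ lifts to the horn: we have $H\circ\sigma=\sigma\circ\tilde H$, where
\begin{equation}\label{e:lift}
\tilde H(t,y)=\Big(t+X_1\circ\sigma,\ \frac{y+t^{-b}X'\circ\sigma}{(1+t^{-1}X_1\circ\sigma)^b}\Big)\equiv(t,y)\mod t^{\ell-b}.
\end{equation}

\begin{lemma}\label{l:E}
Let $M,M'\in\cC_\ell$.
\begin{enumerate}
\item The coefficients of $E_M$ are polynomials in those of $M$, and $E_M$ converges if $M$ is real-analytic. Moreover $E_{M_0}=\sigma$.
\item If $M$ and $M'$ have the same $L$-jet, $L\ge\ell$, then $E_M\equiv E_{M'}$ modulo $t^{L-k-a}$.
\item If $H\in\cG$ and $M=H^{-1}(M')$, then $E_M=E_{M'}\circ\tilde H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Convergence is part of Lemma \ref{l:tougeron}. The only unit inverted in the proof of that lemma comes from the Jacobian determinant, whose leading coefficient does not depend on $M$; this gives polynomial dependence. The same lemma solves $F_0(x)=\sigma$, $\omega(x)=0$, and then $(x,x)$ solves \eqref{e:system} for $M_0$. This proves 1. For 2, the solution for $M$ satisfies the system for $M'$ modulo $t^{L-k}$, and we apply the lemma again.

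For 3, write $H\circ F_M=F_{M'}\circ\phi$; the map $\phi$ has the $\ell$-jet of the identity. By \eqref{e:jets} and the invariance of $I_j$,
\[
(P_j^{M'}\circ\phi)\,Q_j^M=(Q_j^{M'}\circ\phi)\,P_j^M .
\]
Let $(x,x')$ be the solution for $M$. We have $Q_j^M(x)\neq0$, since it is congruent to $Q_j^0(c)$ modulo $t^{a+1}$. It follows that $(\phi\circ x,x')\circ\tilde H^{-1}$ solves the system for $M'$. It is congruent to $(c,c)$ modulo $t^{a+1}$, so uniqueness gives $E_{M'}=E_M\circ\tilde H^{-1}$.
\end{proof}

\subsection{Step 3: Normalization}
The ring $\sigma^*\C[[Z]]$ consists of the series in the monomials $t^iy^\alpha$ with $i\ge b|\alpha|$. Let $\Pi$ be the projection of $\cR$ onto it that deletes all other monomials. We define
\begin{equation}\label{e:NF}
\cN=\{M\in\cC_\ell:\ \Pi E_M=\sigma\}.
\end{equation}
In terms of $Z$, this says that $E_M-Z$ contains only negative powers of $Z_1$.

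Let $L=b\ell+1$, $K\ge L+k+a$ and $M\in\cC_K$. By Lemma \ref{l:E} we can write $E_M=\sigma+t^Lg$, and for $H=\id+X\in\cG$ the condition $H^{-1}(M)\in\cN$ reads
\begin{equation}\label{e:fix}
X\circ\sigma=-\Pi\big((t^Lg)\circ\tilde H\big).
\end{equation}
The right side is divisible by $t^L$, so we put $X\circ\sigma=t^L\eta$. By \eqref{e:lift} we have $(t^Lg)\circ\tilde H=t^L\Psi(t,y,t\eta)$ for a power series $\Psi$, which converges if $g$ does. Thus \eqref{e:fix} becomes
\begin{equation}\label{e:fix2}
\eta=-\Pi'\,\Psi(t,y,t\eta),
\end{equation}
where $\Pi'=t^{-L}\Pi\,t^L$ again deletes a set of monomials. The right side is a contraction for the $t$-adic topology. So \eqref{e:fix2} has a unique solution, with coefficients polynomial in those of $g$. For this solution $t^L\eta$ lies in the range of $\Pi$, hence equals $X\circ\sigma$ for a unique $X$. The order of $X$ is at least $L/b>\ell$, so $\id+X\in\cG$. This proves assertion 1.

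Suppose $M$ is real-analytic. Use the Banach algebra norm $\sum|\eta_{i\alpha}|r^{i+|\alpha|}$, taking the maximum over components; then $\Pi'$ has norm one. On the ball of radius $|\Psi(0)|+1$, the right side of \eqref{e:fix2} has norm at most $|\Psi(0)|+O(r)$ and Lipschitz constant $O(r)$. For small $r$ it has a fixed point there. Thus $X\circ\sigma$ converges, and so does $X$ because $\sigma$ is monomial. This proves assertion 2.

\subsection{Step 4: Completeness}
Let $S_K$ be the real algebraic group of $K$-jets of biholomorphisms that preserve the $K$-jet of $M_0$. For $j\le K$, its image $S_{K,j}$ in the group of $j$-jets is a semialgebraic subgroup, hence a Lie group with finitely many components. These images decrease with $K$, so they stabilize to a group $S_{\infty,j}$. The maps $S_{\infty,j+1}\to S_{\infty,j}$ are onto, and so are the induced maps of Lie algebras. Hence every element of $S_{\infty,\ell}$ is the jet of a formal automorphism of $M_0$, which converges by Theorem \ref{t:1}(a). Likewise, every element of its Lie algebra is the jet of a formal field $X$ whose flow preserves $M_0$.

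Such a flow induces maps $\phi_s$ preserving the $P_j^0/Q_j^0$. Differentiating at $s=0$ gives $\Theta\dot\phi=0$, so $\dot\phi=0$, $X\circ F_0=0$ and $X=0$. Therefore $S_{\infty,\ell}$ is finite. Since $M_0\in\cN$, the uniqueness in assertion 1 gives $\Gamma\cap\cG=\{\id\}$. Thus $\Gamma\cong S_{\infty,\ell}$ is finite.

Increase $K$ so that $S_{K,\ell}=S_{\infty,\ell}$. An equivalence $H$ from $M$ to $M'$, both in $\cC_K$, then has the $\ell$-jet of some $\gamma\in\Gamma$. The map $H\circ\gamma^{-1}\in\cG$ sends $\gamma(M)$ to $M'$, so these have the same normal form. The converse follows from assertion 2. This proves Theorem \ref{t:2}.

\section{Perturbations of a quadric: Proof of Theorem \ref{t:3}}

\subsection{Step 1: Preparation of the quadric}
We write $\zeta=(\chi,\tau)$ for the complexification of $(\bar z,\bar w)$, and put
\[
\rho^0=(z_1\chi_1,\ z_1\chi_2+z_2\chi_1)\ \text{ in case (i)},\qquad \rho^0=(z_1\chi_1,\dots,z_d\chi_d)\ \text{ in case (ii)}.
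\]

\begin{lemma}\label{l:prep}
After a quasihomogeneous change of coordinates and a linear change of $\rho$, the following hold.
\begin{enumerate}
\item $\sum_j|\rho_j-\rho_j^0|_1\le1/8$.
\item There is a constant $C$ such that for all $Z\in\T$ and $\xi\in\C^N$ one can find $\zeta$ with
\[
\rho(Z,\zeta)=0,\qquad \max_i|\zeta_i|\le1/4,\qquad |\xi|\le C\,|\rho_Z(Z,\zeta)\,\xi| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), multiplying $w$ by a constant and adding a quadratic form in $z$ to it, we keep the form \eqref{e:codim2} and achieve $\bar e^tAe=1$. Write $A=J_1+iJ_2$ with $J_1,J_2$ Hermitian. The linear forms $z_1=\bar e^tJ_1z$ and $z_2=\bar e^tJ_2z$ are independent and take the values $1$ and $0$ at $e$. Complete them by coordinates vanishing at $e$, and put $z'=(z_2,\dots,z_n)$. Then
\[
\rho_1=|z_1|^2+h_1(z',\bar z')+2\real B(z)-\real w,\qquad \rho_2=2\real(z_1\bar z_2)+h_2(z',\bar z')-\imag w,
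\]
where $h_1,h_2$ are Hermitian forms and $B$ has no term $z_1^2$. Assign the exponents $0,1,2$ to $z_1,z',w$.

In case (ii), write $J(u,v)=(\bar v^tJ_ju)_j$, and denote the polar form of $B_j$ by $B_j(u,v)$. We construct $e_1,\dots,e_d$ such that all $B_j$ vanish on their span, $J(e_r,e_s)=0$ for $r\ne s$, and the vectors $J(e_r,e_r)$ form a basis of $\R^d$. Given the $e_s$ with $s<r$, the conditions $J(e,e_s)=0$ and $B_j(e,e_s)=B_j(e)=0$ define a cone of codimension less than $2d^2$. Let $c\in\R^d\setminus\{0\}$ annihilate the $J(e_s,e_s)$. Suppose $c\cdot J(e,e)$ vanished on an irreducible component of the cone. By polarization, the form $c\cdot J$ would vanish on the span of that component, and so would have rank less than $4d^2$. Hence we can choose $e_r$ in the cone with $c\cdot J(e_r,e_r)\neq0$. Take $e_1,\dots,e_d$ as the first basis vectors. After a linear change of $\rho$, we have $\rho_j=|z_j|^2$ on their span. Assign the exponent $0$ to $z_1,\dots,z_d$ and $1$ to the other variables.

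In both cases, the monomials of $\rho_j^0$ are exactly the monomials of $\rho_j$ of lowest total exponent, and this remains true for all nearby real exponents $(a_1,\dots,a_N)$. If we replace $Z_i$ by $\epsilon^{a_i}Z_i$ and divide each $\rho_j$ by the appropriate power of $\epsilon$, then $\rho\to\rho^0$ as $\epsilon\to0$. This gives 1.

The function $\rho^0(Z,\cdot)$ is linear and depends only on $\zeta_1,\dots,\zeta_d$, with a matrix that is invertible for $Z\in\T$. So for small $\epsilon$ we can solve $\rho(Z,\zeta)=0$ for these variables in terms of $\eta=(\zeta_{d+1},\dots,\zeta_N)$, $\max|\eta_i|\le1/4$. The solution $\zeta(Z,\eta)$ is continuous, holomorphic in $\eta$, and has all components of modulus at most $1/4$. By compactness, 2 will follow if
\begin{equation}\label{e:span}
Z\in\T\ \text{ and }\ \rho_Z(Z,\zeta(Z,\eta))\,\xi=0\ \text{ for all }\eta\quad\Longrightarrow\quad\xi=0 .
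\end{equation}

The complexified quadric has a polynomial parametrization $(F,\bar F)$ by $\C^m$. By the conjugate of \eqref{e:nondeg} there is a polynomial $\Delta\not\equiv0$ on $\C^m$ such that, at each point where $\Delta\ne0$, the map $F$ is a submersion and no $\xi\neq0$ satisfies $\rho_Z\xi=0$ on the germ of the fiber of $F$. Since $\{\Delta=0\}$ has dimension at most $m-1$, it meets $F^{-1}(Z)$ in dimension less than $m-N$ for $Z$ outside the zero set of a polynomial $P\not\equiv0$. Fix $P$ before rescaling, and choose the $a_i$ so that its monomials have distinct total exponents. For small $\epsilon$ one monomial dominates, and the rescaled $P$ has no zero on $\T$. For $Z\in\T$, the points $(Z,\zeta(Z,\eta))$ fill a manifold of dimension $N-d=m-N$ in the fiber, so $\Delta\ne0$ at one of them. This proves \eqref{e:span}.
\end{proof}

We fix these coordinates and define $\cN_\rho$ in them.

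\subsection{Step 2: Estimates for the linear operator}

\begin{lemma}\label{l:div}
Every real quasihomogeneous polynomial $G$ in the ideal $(\rho)$ can be written $G=\sum V_j\rho_j$ with $V$ real, quasihomogeneous, and $\|V\|\le8\|G\|$.
\end{lemma}

\begin{proof}
In a fixed weight, let $D$ and $D^0$ be the maps $V\mapsto\sum V_j\rho_j$ and $V\mapsto\sum V_j\rho_j^0$ on complex polynomials. We claim that each $G$ in the range of $D^0$ has a preimage of norm at most $4\|G\|$. In case (ii), divide each monomial of $G$ by one of the $z_j\chi_j$. In case (i), we may assume that no monomial of $V_2$ is divisible by $z_1\chi_1$. The polynomials
\[
G|_{\chi_1=0}=z_1\chi_2\,V_2|_{\chi_1=0},\qquad G|_{z_1=0}=z_2\chi_1\,V_2|_{z_1=0}
\]
have no monomial in common, so $\|V_2\|\le\|G\|$. Then $\|V_1\|=\|G-V_2\rho_2^0\|\le3\|G\|$, and the claim follows.

Thus the nonzero singular values of $D^0$ are at least $1/4$, while $\|D-D^0\|\le1/8$. Both $\rho$ and $\rho^0$ are regular sequences of $d$ elements of weight $2$. Their ideals therefore have the same Hilbert function, so $D$ and $D^0$ have the same rank. Hence the nonzero singular values of $D$ are at least $1/8$. Finally, conjugation is an isometry, so we may replace $V$ by its real part.
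\end{proof}

\begin{proposition}\label{p:est}
We have $\fg_\nu=0$ for large $\nu$. For $\nu\ge1$, every $\R^d$-valued polynomial $R$ of weight $\nu+2$ can be written
\[
R=\Phi-\cL(X,V),\qquad\Phi\in\cN_\rho,\quad X\perp\fg_\nu,
\]
where $(X,V,\Phi)=\mathcal S(R)$ is real linear in $R$ and $\|X\|+\|V\|+\|\Phi\|\le C\|R\|$, with $C$ independent of $\nu$.
\end{proposition}

\begin{proof}
Let $G=\cL(X,V)$ with $X$ of weight $\nu$. Given $Z\in\T$, choose $\zeta$ by Lemma \ref{l:prep} for $\xi=X(Z)$. Since $\rho(Z,\zeta)=0$, we have
\[
\rho_Z(Z,\zeta)X(Z)=G(Z,\zeta)-\rho_\zeta(Z,\zeta)\bar X(\zeta).
\]
The Cauchy--Schwarz inequality gives $|G(Z,\zeta)|\le C\|G(Z,\cdot)\|$. The monomials of $X$ have degree at least $\nu/2$, so it also gives $|\bar X(\zeta)|\le C2^{-\nu/2}\|X\|$. Therefore
\[
|X(Z)|\le C\|G(Z,\cdot)\|+C2^{-\nu/2}\|X\|\qquad(Z\in\T).
\]
Taking the norm in $L^2(\T)$ and absorbing the last term, we obtain
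\begin{equation}\label{e:key}
\|X\|\le C\|\cL(X,V)\|
\end{equation}
for all large $\nu$. In particular $\fg_\nu=0$ for these $\nu$.

Given $R$, let $\Phi$ be its orthogonal projection on $\cN_\rho$. There is a unique $X\perp\fg_\nu$ such that $\cL(X,V)=\Phi-R$ for some $V$, and we take the $V$ of least norm. These choices are linear. For large $\nu$, \eqref{e:key} bounds $X$. It then bounds $V\rho=\Phi-R-\cL(X,0)$, and Lemma \ref{l:div} bounds $V$. The remaining weights are finite in number.
\end{proof}

\subsection{Step 3: The formal normal form}
Put $\tilde\rho=\rho+\tilde\Phi$. We look for $H=\id+X$, a real matrix $V$ of positive weight, and $\Phi\in\cN_\rho$ with $\tilde\rho(H,\bar H)=(1-V)(\rho+\Phi)$. Let $q(z,\bar z)$ be the part of $\rho$ that is independent of $w$, and write $X=(f,g)$. The equation becomes
\begin{equation}\label{e:conj}
\Phi-\cL(X,V)=q(f,\bar f)+\tilde\Phi(Z+X,\bar Z+\bar X)+V\Phi=:\mathcal T(X,V,\Phi).
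\end{equation}
No unknown is differentiated here, and none is composed with another.

Choose a polynomial matrix $V^Y$ of positive weight with $\cL(Y,V^Y)=0$, and apply $\mathcal S$ weight by weight. It suffices to solve
\begin{equation}\label{e:fixQ}
(X,V,\Phi)=(Y,V^Y,0)+\mathcal S\,\mathcal T(X,V,\Phi).
\end{equation}
The part of $\mathcal T$ of weight $\nu+2$ involves only $X_\mu,V_\mu,\Phi_{\mu+2}$ with $\mu<\nu$. So \eqref{e:fixQ} has a formal solution.

For uniqueness, let $(H,\Phi)$ and $(H',\Phi')$ be two pairs as in the theorem, and suppose $X_\mu=X'_\mu$ and $\Phi_{\mu+2}=\Phi'_{\mu+2}$ for $\mu<\nu$. We have $\tilde\rho(H',\bar H')=C'(\rho+\Phi')$ for a matrix $C'$, and $C'(0)=1$ by comparison of the terms of weight $2$. On the formal manifold $\{\rho+\Phi=0\}$ this gives
\[
\tilde\rho(H',\bar H')-\tilde\rho(H,\bar H)=C'(\Phi'-\Phi).
\]
The terms of lowest weight show that $\cL(X'_\nu-X_\nu,0)=\Phi'_{\nu+2}-\Phi_{\nu+2}$ on $\cQ$, that is, modulo $(\rho)$. Thus $\Phi'_{\nu+2}-\Phi_{\nu+2}$ lies both in $\cN_\rho$ and in the image of $\cL$, and it vanishes. Then $X'_\nu-X_\nu\in\fg_\nu$, and it vanishes because $X$ and $X'$ have the same projection on $\fg_+$.

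\subsection{Step 4: Convergence}
For a series $P=\sum P_\nu$, decomposed by weight, put
\[
[P]=2^N\sum_\nu(\nu+1)^N\|P_\nu\|.
\]
There are at most $(\mu+1)^{2N}$ monomials of weight $\mu$, so $|P_\mu|_1\le(\mu+1)^N\|P_\mu\|$. For $\mu\le\nu$ it follows that
\[
(\mu+\nu+1)^N\|P_\mu Q_\nu\|\le2^N(\mu+1)^N(\nu+1)^N\|P_\mu\|\,\|Q_\nu\|.
\]
Hence $[PQ]\le[P][Q]$, and the series with $[P]<\infty$ form a Banach algebra of convergent series. By Proposition \ref{p:est}, $\mathcal S$ is bounded for this norm.

Suppose $\tilde\Phi$ converges. The dilations $\delta_s(z,w)=(sz,s^2w)$, $s>0$, preserve $\cN_\rho$ and commute with the projection on $\fg_+$. Conjugating by $\delta_s$ replaces $\tilde\Phi$ by $s^{-2}\tilde\Phi\circ\delta_s$, and makes $(Y,V^Y)$ of size $O(s)$. On the ball of radius $r\le1$, the map $\mathcal T$ then has norm at most $C(r^2+s)$ and Lipschitz constant at most $C(r+s)$, for small $s$. Indeed, $q(f,\bar f)$ and $V\Phi$ are quadratic, and the rescaled $\tilde\Phi$ has majorant series of size $O(s)$ on any fixed polydisc. Choosing first $r$ and then $s$ small, we solve \eqref{e:fixQ} by contraction. Undoing the dilation gives a convergent pair $(H,\Phi)$, which is the formal one by uniqueness. This proves Theorem \ref{t:3}.

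\section{On singularities of codimension two}

\begin{proof}[Proof of Corollary \ref{c:4}]
We first show that (i) implies holomorphic nondegeneracy if $A$ is invertible. The fiber of the complexified quadric over $Z=(e,0)$ is a graph over the hypersurface $\chi^tAe+\bar B(\chi)=0$, which is smooth at $0$ with conormal $Ae$. If $\xi=(f,g)$ satisfies $\rho_Z\xi=0$ there, then
\[
\chi^tAf+2B(e,f)-g=0,\qquad\chi^tA^*f+2B(e,f)=0
\]
on this hypersurface. So $Af$ and $A^*f$ are multiples of $Ae$. The first condition makes $f$ a multiple of $e$, the second then gives $f=0$, and $g=0$ follows. This proves the conjugate of \eqref{e:nondeg}.

Now let $A$ be invertible, and let $B=0$ or $\operatorname{rank}B\ge3$. The cone $\{B=0\}$ is irreducible and spans $\C^n$. By polarization, $\bar e^tAe$ cannot vanish on an open subset of it. If $A$ is not a multiple of a Hermitian matrix, then $A^{-1}A^*$ is not scalar, and the cone does not lie in the union of its eigenspaces. So (i) holds for a general $e$ in the cone. If $A$ is a multiple of a Hermitian matrix, a change of $w$ makes it Hermitian. Then $w$ is real on $\cQ$, and $\fg_+$ contains $w^j(z\cdot\partial_z+2w\partial_w)$ for all $j\ge1$, so the conclusion of Theorem \ref{t:3} fails.

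This also gives a dense open set of quadrics when $n\ge3$. For $n=2$, a nondegenerate $B$ has a null vector $e$, which depends continuously on $B$ locally, and the conditions on $A$ for this vector are open and dense.
\end{proof}

Perturbations of the Hermitian quadrics, such as those studied in \cite{HY2,Bu}, are not covered by Theorem \ref{t:3}. Theorem \ref{t:2} applies to them outside a set of infinite codimension, and Theorem \ref{t:1}(b) reaches symmetric examples too. For instance, $w=|z_1|^2+|z_2|^2+i|z_1|^4$ has a torus of automorphisms. It is generic on a dense set and lies in a strictly pseudoconvex hypersurface, so it is holomorphically nondegenerate. In the coordinates $(z,\chi)$ of its complexification, take $x_1=(0,\chi(t))$ and $x_2=((t_1,t_2),\chi(t))$, where $\chi(t)=(t_2t_3,\,-t_1t_3+it_1^2t_2t_3^2)$. Then
\[
F\circ x_1=0,\qquad\bar F\circ x_2=\bar F\circ x_1,\qquad F\circ x_2=\big(t_1,t_2,2i(t_1t_2t_3)^2\big),
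\]
so the germ is of finite type. We do not know whether every holomorphically nondegenerate quadric of finite type admits a convergent normal form that is linear in the real defining function.

\appendix
\section{Tools from analytic and algebraic geometry}

We use the following classical theorems.
\begin{itemize}
\item[(A1)] (Artin \cite{Ar}) A formal solution $u(t)$ of a finite system of analytic equations $R(t,u)=0$ agrees to any prescribed order with a convergent solution.
\item[(A2)] (Eakin and Harris \cite{EH}) If $G$ is a formal series in $N$ variables, $F\colon(\C^s,0)\to(\C^N,0)$ is holomorphic of generic rank $N$, and $G\circ F$ converges, then $G$ converges.
\item[(A3)] (Rosenlicht \cite{Ro}) If an algebraic group acts on an irreducible complex variety $\Sigma$, there are a nonempty invariant Zariski open set $\Sigma^0$ and a finite tuple $I$ of invariant regular functions on $\Sigma^0$ whose fibers are the orbits. Shrinking $\Sigma^0$, we may assume that it is smooth and that $I$ has constant rank. Then $\ker dI$ is the tangent space of the orbit.
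\item[(A4)] (Riquier--Janet theory; see \cite{Ja} and \cite[Chapter VIII]{Ri}) Consider a finite system of linear partial differential equations with holomorphic coefficients on a ball. At each point outside a proper analytic subset, every formal solution agrees to any prescribed order with a holomorphic solution. The subset is the union of the polar sets met in completing the system to a passive orthonomic one; elsewhere Riquier's existence theorem applies with polynomial initial data.
\end{itemize}

The next lemma is of the kind used in \cite{Mi,BMR}. We include the proof.

\begin{lemma}\label{l:artin}
Let $R\in(\C\{t,u\}[[y]])^r$, where $u\in\C^r$. Let $u(t,y)$ be a formal solution of $R=0$, with $u(0)=0$, at which $\det R_u\not\equiv0$. Then $u\in\C\{t\}[[y]]^r$.
\end{lemma}

\begin{proof}
Let $q$ be the order in $y$ of the determinant, and let $L>q$. The congruence $R\equiv0$ modulo $(y)^L$ is a finite analytic system for the coefficients $u_\beta(t)$ of $y^\beta$, $|\beta|<L$. By (A1), for each $s$ it has a convergent solution $u'\equiv u$ modulo $(t)^s+(y)^L$. We have $R(u')-R(u)=\mathcal A\,(u'-u)$ with $\mathcal A\equiv R_u(u)$ modulo the same ideal. For large $s$, the order in $y$ of $\det\mathcal A$ is at most $q$. Since $\det\mathcal A\cdot(u'-u)\in(y)^L$, we get $u'-u\in(y)^{L-q}$. So $u_\beta$ converges for $|\beta|<L-q$, and $L$ is arbitrary.
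\end{proof}

Finally we need a form of Tougeron's implicit function theorem \cite{To}.

\begin{lemma}\label{l:tougeron}
Let $\cR=\C[[t,y]]$, $f\in\C[[t,y,\xi]]^r$ with $\xi\in\C^r$, and $\xi_0\in t\cR^r$. Suppose that $\det f_\xi(\xi_0)$ divides $t^a$ in $\cR$, and that $f(\xi_0)\equiv0$ modulo $t^L$ with $L>2a$. Then $f=0$ has a unique solution $\xi\equiv\xi_0$ modulo $t^{a+1}$. It satisfies $\xi\equiv\xi_0$ modulo $t^{L-a}$, and it converges if $f$ and $\xi_0$ do.
\end{lemma}

\begin{proof}
The matrix $t^af_\xi(\xi_0)^{-1}$ has entries in $\cR$. Substitute $\xi=\xi_0+t^a\eta$ and multiply the equation by $t^{-a}f_\xi(\xi_0)^{-1}$. It takes the form $\eta+O(\eta^2)=t^{L-2a}h$ with $h\in\cR^r$, to which the ordinary implicit function theorem applies.
\end{proof}

\end{document}
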